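\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\be{{\mathbf e}}
\newcommand\ind{{\mathsf t}}
\newcommand\eps{\varepsilon}

\begin{document}
\begin{center}{\bf\Large Ergodic automorphisms of compact abelian groups\\[3pt] are finitarily Bernoulli}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip10pt
\noindent{\it Key words}: Finitary isomorphisms, Bernoulli shifts, ergodic group automorphisms, solenoids, specification.
\vskip5pt
\begin{center}{\bf Abstract}\end{center}
Let $T$ be an ergodic automorphism of a compact metrizable abelian group. We show that $T$ is isomorphic to a Bernoulli shift by a map which, like its inverse, is continuous on a set of full measure. No assumption is made on expansiveness, dimension or entropy. This answers a question going back to Lind, and shows that entropy classifies these automorphisms up to finitary isomorphism. The proof labels pieces of unstable leaves at a resolution tied to the time scale, a balance resembling one used by Dedecker, Merlev\`ede and P\`ene.

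\section{Introduction}

Let $X$ be a nontrivial compact metrizable abelian group with Haar probability measure $\mu$, and let $T$ be an ergodic automorphism of $X$. We fix a translation invariant distance on $X$ and write $\|x\|$ for the distance from $x$ to $0$.

Katznelson \cite{Ka} proved that $T$ is isomorphic to a Bernoulli shift when $X$ is a torus. Lind \cite{L77} and Miles and Thomas \cite{MT} proved it for every $X$. These isomorphisms come from Ornstein's theory and are only measurable. Keane and Smorodinsky \cite{KS1,KS2} showed that finite-state mixing Markov chains of equal entropy are \emph{finitarily} isomorphic: the isomorphism and its inverse are continuous once null sets have been removed. Through Markov partitions, their result applies to hyperbolic automorphisms of the torus.

This raised the question whether every ergodic group automorphism is finitarily isomorphic to a Bernoulli shift (see Section 3.3 of the survey \cite{Se}). Smorodinsky observed that the following condition is necessary: for every nonempty open set $U$,
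\begin{equation}\label{rec}
\mu\{x\in U : T^ix\notin U \text{ for } 1\le i\le n\}\ \text{ decays exponentially in } n .
\end{equation}
Lind \cite{L82b} proved that \eqref{rec} always holds. Rudolph \cite{Ru} proved that \eqref{rec} is sufficient for countable-state mixing Markov chains of finite entropy. It is not sufficient in general, since Gabor \cite{Ga} has built a finitary factor of a Bernoulli shift which is not finitarily isomorphic to one. Moreover, Markov partitions are not available when $T$ has neutral directions: already on the torus, fine smooth partitions then fail to be weak Bernoulli \cite{L82a}.

In Theorem \ref{field} we treat multiplication by an element of a global field. The neutral directions may then be archimedean, and they may also fill infinitely many finite places, as for the doubling map on the dual of $\Q$. Our main result, Theorem \ref{main}, answers the question positively for all compact metrizable abelian groups, including those of infinite dimension or infinite entropy. It relies on Theorem \ref{field} and on two general propositions, on extensions and on infinite products, which are proved in the appendix.

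\section{Finitary isomorphisms for ergodic group automorphisms}

We first fix some vocabulary. All spaces are separable metric spaces with a Borel probability measure. Countable alphabets are discrete, and products carry the product topology. A map is \emph{almost continuous} (a.c.) if its restriction to a set of full measure is continuous. A \emph{finitary isomorphism} is an isomorphism of measure preserving systems which is a.c.\ and has an a.c.\ inverse. Compositions and countable products of finitary isomorphisms are finitary isomorphisms. We shall use two published results.

\begin{itemize}
\item[(R)] (Rudolph \cite{Ru}, with \cite{KS1}.) A stationary mixing Markov chain with countably many states, finite entropy and exponentially decaying return times is finitarily isomorphic to every finite-state Bernoulli shift of the same entropy.
\item[(P)] (Petit \cite{Pe}.) Two Bernoulli shifts with countable alphabets and infinite entropy are finitarily isomorphic.
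\end{itemize}

The dual group $M$ of $X$ is a countable module over $\mathcal R=\Z[\ind,\ind^{-1}]$, where $\ind$ acts as the dual of $T$. We write $X=\widehat M$. The automorphism $T$ is ergodic if and only if $\ind^n-1$ is injective on $M$ for every $n\ge1$, and it is then mixing.

Let now $K$ be a global field, and let $\lambda\in K^*$ not be a root of unity. Let $S$ be the finite set of places $v$ which are archimedean or satisfy $|\lambda|_v\neq1$, and let $\mathcal O=\{\beta\in K: |\beta|_v\le1 \text{ for all } v\notin S\}$.

\begin{Theorem}\label{field}
Let $M$ be an additive group such that $\mathcal O\subset M\subset K$ and $\lambda M=M$. The automorphism of $\widehat M$ dual to multiplication by $\lambda$ is finitarily isomorphic to a finite-state Bernoulli shift.
\end{Theorem}

The general statement is the following.

\begin{Theorem}\label{main}
Every ergodic automorphism of a nontrivial compact metrizable abelian group is finitarily isomorphic to a Bernoulli shift with a countable alphabet. The alphabet can be taken finite if the entropy is finite. Two such automorphisms are finitarily isomorphic if and only if they have the same entropy.
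\end{Theorem}

For instance, the doubling map on $\widehat\Q$ and multiplication by $\ind$ on the dual of $\F_2(\ind)$ are both finitarily isomorphic to fair coin tossing. Multiplication by $\ind$ on the dual of $\Q(\ind)$ is finitarily isomorphic to the shift on $(\R/\Z)^{\Z}$. Non-abelian groups are not considered in this paper.

\begin{Remark}{\rm
In general the coding cannot have finite mean range. Assume that $0$ is the only homoclinic point of $T$, as is the case for irreducible non-hyperbolic automorphisms of the torus \cite{LS}. Suppose that, for every $\eps$, the number of symbols needed to locate the point within $\eps$ is integrable. By the Borel--Cantelli lemma, resampling one symbol moves the point by a homoclinic point, hence not at all. The coding would therefore be constant.}
\end{Remark}

The proof of Theorem \ref{field} has features in common with the method of Dedecker, Merlev\`ede and P\`ene \cite{DMP}. They work with the filtration by pieces of unstable leaves of \cite{L82a,LB}. Since Fourier series truncated at frequency $N$ equidistribute in time $O(\log N)$, they can let $N$ grow like a power of the time scale. We use such a truncation in Lemma \ref{equi}, and a similar balance appears in our coding. We label pieces of unstable leaves by independent symbols, which leave the neutral coordinate undetermined. A word of length $O(k)$ can correct this coordinate at resolution $2^{-k}$. We arrange that such words occur with frequency $2^{-\eta k}$, with $\eta$ small, so that after time $t$ the coordinate is known up to a large negative power of $t$. The finite places outside $S$ are truncated too, at a level which grows slowly with $t$.

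Several other devices are borrowed. The set of Lemma \ref{nice} is a ``nice set'' in the sense of \cite{RL,Pi}, and it serves as the base of a tower as in \cite{Yo}. Changing labels in order to synchronize is the idea of road colouring \cite{AGW} and of \cite{HR}. Decoding is by coupling from the past \cite{PW}. The splitting of extensions by means of specification is due to Lind \cite{L78}, who considered its finitary form in \cite{L81}.

\section{Proofs of Theorems \ref{field} and \ref{main}}

We write $a\ll b$ for $a\le Cb$. The positive constants $c,C$ may change from line to line. For standard facts on global fields we refer to \cite{We}.

\subsection{Proof of Theorem \ref{field}}

\paragraph{Coordinates.}
On $K_S=\prod_{v\in S}K_v$ we set $|y|=\max_v|y_v|_v$, using the usual modulus at archimedean places and the normalized absolute value at the others. Write $K_S=E^u\times E$ and $E=E^s\times E^c$, where $E^u$, $E^s$, $E^c$ collect the places at which $|\lambda|_v$ is $>1$, $<1$, $=1$ respectively. By Kronecker's theorem and the product formula, $E^u$ and $E^s$ are nontrivial. The space $E^c$ is archimedean, and we identify it with $\R^d$, $d\ge0$.

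Fix $\kappa<1$ bounding the norms of $\lambda^{-1}$ on $E^u$ and of $\lambda$ on $E^s$. Multiplication by $\lambda$ does not expand distances in $E$. It multiplies the Haar measure $m$ of $E^u$ by some $\Lambda>1$, and that of $E$ by $\Lambda^{-1}$. Open balls centred at $0$ in $K_S$, $E^u$, $E$ are denoted by $B(r)$, $B^u(r)$, $B_E(r)$, and $B(z,r)=z+B_E(r)$ for $z\in E$.

The ring $\mathcal O$ is a cocompact lattice in $K_S$. Let $\chi$ be a product of nontrivial characters of the fields $K_v$, and define $\be:K_S\to X$ by $\be(y)(\beta)=\chi(\beta y)$. Then $T\be(y)=\be(\lambda y)$. Let $G\subset X$ be the annihilator of $\mathcal O$ and $\Gamma=\be^{-1}(G)$. Then $\Gamma$ is a cocompact lattice and $X/G=K_S/\Gamma$.

The group $M$ is an increasing union of $\lambda$-invariant lattices $\mathcal O=M_0\subset M_1\subset\cdots$, of the form $M\cap\beta^{-1}\mathcal O$. Their annihilators $G=G_0\supset G_1\supset\cdots$ are invariant open subgroups of $G$. The sets $\be(B(\eps))+G_j$ form a basis of neighbourhoods of $0$ in $X$.

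A \emph{rectangle} is a product over places of sets of diameter at most $2$, which are convex at archimedean places and are balls at the others. The points within distance $\eps$ of both a rectangle and its complement form a set of measure $O(\eps)$, uniformly in the rectangle.

\begin{Lemma}\label{equi}
There are $c>0$ and constants $C_j$ such that, for all $j,n\ge0$, all $x\in X$ and all rectangles $P\subset E^u$, $P'\subset K_S$,
$$\big|\,m\{u\in P: x+\be(\lambda^nu)\in\be(P')+G_j\}-m(P)\,\mu(\be(P')+G_j)\big|\le C_je^{-cn}.$$
\end{Lemma}

\noindent{\bf Proof.} We work on $X/G_j=\widehat{M_j}$, a quotient of $K_S$ by a lattice, and implied constants may depend on $j$. Let $0\le\varphi\le1$ have Lipschitz constant at most $N^{1/4}$. Convolve $\varphi$ with Fej\'er kernels of order $N$ in the real coordinates, and with normalized indicators of balls of radius $1/N$ at the finite places. This changes $\varphi$ by $O(N^{-1/4})$ uniformly and keeps its mean. The result is a trigonometric polynomial with coefficients bounded by $1$ and frequencies $\beta\in M_j$, $|\beta|\ll N$.

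For some $\delta$ independent of $j$ there are $O(N^\delta)$ such frequencies, and by the product formula each nonzero one has $|\beta|_v\gg N^{-\delta}$ for every $v\in S$. Integrating along one expanding place $v$ gives $|\int_P\chi(\beta\lambda^nu)\,dm(u)|\ll|\beta\lambda^n|_v^{-1}\ll N^\delta\kappa^n$. Hence
$$\Big|\int_P\varphi(x+\be(\lambda^nu))\,dm(u)-m(P)\int\varphi\,d\mu\Big|\ll N^{-1/4}+N^{2\delta}\kappa^n .$$
The indicator of $\be(P')+G_j$ lies between two such functions whose means differ by $O(N^{-1/4})$. We take $N=\kappa^{-n/(2\delta+1)}$. $\square$

\medskip
Consequently there is an integer $n_0\ge2$, with $\kappa^{n_0}\le1/2$ and $\Lambda^{n_0}\ge8$, having the following property. For each $j$, for $k$ large enough depending on $j$, for $n\ge n_0k$ and $x\in X$,
\begin{equation}\label{dense}
\text{every ball of radius $2^{-k}$ in $E^u$ contains a $w$ with }\ \be(\lambda^nw)\in x+\be(B(2^{-k}))+G_j .
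\end{equation}

Let $\mathcal Q_t$, $t\ge0$, be the partition of $E^u$ into \emph{boxes} defined as follows. At an archimedean place we use dyadic intervals or squares of side $2^{-\lceil t\log_2|\lambda|_v\rceil}$. At a finite place we use closed balls of radius $|\lambda|_v^{-t}$. These partitions are nested, and for $Q\in\mathcal Q_t$ the set $\lambda^tQ$ is a rectangle containing a ball of radius $1/4$.

\paragraph{A Markov set.}
Fix $N_0$ with $\kappa^{N_0}\le1/6$, and $p\in K_S$ whose image in $X/G$ is not periodic. Choose $r_0<1/100$ such that $B(20r_0)\cap\Gamma=\{0\}$ and such that the image of $p+B(5r_0)$ in $X/G$ is disjoint from its first $N_0$ iterates. Put $D=B_E(r_0)$ and
$$[u,z,g]=\be(p+u+z)+g\qquad(u\in E^u,\ z\in E,\ g\in G).$$
For $b=(n,\gamma)$, with $n\ge0$ (the \emph{depth}) and $\gamma\in\Gamma$, write $\lambda^np-p-\gamma=\upsilon_b+\tau_b$ with $\upsilon_b\in E^u$, $\tau_b\in E$. Let $\psi_b(u)=\lambda^{-n}(u-\upsilon_b)$. Then
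\begin{equation}\label{branch}
T^n[\psi_b(u),z,g]=[u,\ \lambda^nz+\tau_b,\ T^ng+\be(\gamma)] .
\end{equation}

\begin{Lemma}\label{nice}
There is an open set $V$, with $B^u(r_0)\subset V\subset B^u(2r_0)$ and $m(\partial V)=0$, having the following properties.
\begin{itemize}
\item[1.] If $b$ has positive depth and $|\tau_b|<2r_0$, then $V_b=\psi_b(V)$ is contained in $V$ or disjoint from $V$.
\item[2.] For a ball $D'\subset D$, let $\Omega(D')=\{[u,z,g]:u\in V,z\in D',g\in G\}$, and let $q_n(z,D')$ be the proportion of $u\in V$ such that $T^n[u,z,0]\in\Omega(D')$. Then, uniformly in $z\in D$ and in $D'$,
\begin{equation}\label{count}
|q_n(z,D')-\mu(\Omega(D'))|\le Ce^{-cn}.
\end{equation}
\end{itemize}
\end{Lemma}

\noindent{\bf Proof.} We only consider pairs $b$ with $|\tau_b|<2r_0$, and set $U_b=\psi_b(B^u(2r_0))$, $U'_b=\psi_b(B^u(3r_0))$. If $u\in U'_b\cap U'_{b'}$, the orbit of $p+u$ in $X/G$ lies in $p+B(3r_0)$ at both depths. By the choice of $r_0$, either $b=b'$ or the depths differ by more than $N_0$.

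Call a finite family of sets $U_b$ linked if its intersection graph is connected. We claim that a linked family has a unique member $U_b$ of least depth, and that its union lies in $U'_b$. We argue by induction on its size. Remove the members of least depth $n$. Each linked component of the rest lies in some $U'_{b'}$ and meets some $U_b$ of depth $n$, so that $b'$ has depth greater than $n+N_0$. The image of this component by $\psi_b^{-1}$ therefore has diameter less than $r_0$, and the component lies in $U'_b$. The sets $U'_b$ of depth $n$ being disjoint, the claim follows.

Let $V$ be the union of $B^u(r_0)$ and of all linked families of sets $U_b$ of positive depth which meet $B^u(r_0)$. Comparing with $b=(0,0)$, we see that such a family has least depth greater than $N_0$, hence diameter less than $r_0$. Thus $V\subset B^u(2r_0)$. By construction each $U_b$ of positive depth is contained in $V$ or disjoint from it, which gives Item 1.

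By Lemma \ref{equi} there is $n_1\ge1$ such that each $Q\in\mathcal Q_t$ contains a point $u$ for which $T^{t+n_1}(p+u)\in p+B(r_0)$ in $X/G$. Hence, for some fixed $n_2$, each $Q\in\mathcal Q_t$ contains a box of $\mathcal Q_{t+n_2}$ lying in some $U_b$ of positive depth. It follows that the boxes of $\mathcal Q_t$ which meet both $V$ and its complement have total measure $O(e^{-ct})$. In particular $m(\partial V)=0$. Approximating $V$ from inside and outside by $O(\Lambda^t)$ boxes and applying Lemma \ref{equi}, we bound the left side of \eqref{count} by $O(e^{-ct}+\Lambda^{2t}e^{-cn})$. We take for $t$ a small multiple of $n$. $\square$

\medskip
Let $\Omega=\Omega(D)$. The elements $\xi=(z,g)$ of $\Xi=D\times G$ are called \emph{states}. A pair $b$ of depth $n\ge1$ is a \emph{branch} from $z$, or from $\xi$, if $V_b\subset V$ and if its \emph{endpoint} $\lambda^nz+\tau_b$ belongs to $D$. It acts on $\xi$ by the affine map appearing in \eqref{branch}.

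By Item 1, the set of $u\in V$ such that $T^n[u,\xi]\in\Omega$ is the disjoint union of the sets $V_b$ over the branches of depth $n$. Thus $\Lambda^nq_n(z,D')$ is the number of these branches which end in $D'$. By \eqref{branch}, the deeper branches whose sets meet $V_b$ are exactly the concatenations of $b$ with a branch from its endpoint, and their sets are contained in $V_b$.

\paragraph{Labellings.}
A function on $\Xi$ is \emph{tame} if it takes finitely many values, depends on $g$ only modulo some $G_j$, and if, outside a set of $z$ of measure $O(\eps)$, it is constant on $(B(z,\eps)\cap D)\times\{g\}$ for every $g$. A \emph{labelling} consists of the following data.
\begin{itemize}
\item[(L1)] A countable alphabet with \emph{durations} $R(a)\ge1$, such that $P(a)=\Lambda^{-R(a)}$ is a probability under which $R$ has an exponential moment.
\item[(L2)] For each letter $a$, a branch $b(\xi,a)$ from $\xi$ of depth $R(a)$, tame in $\xi$, such that for each $\xi$ the sets $V_{b(\xi,a)}$ are disjoint. By (L1) they cover $V$ up to a null set.
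\item[(L3)] A set $Y\subset\Omega$ of positive measure with a.c.\ indicator, of the form $\{[u,\xi]:u\in V,\xi\in\Xi'\}$ up to a null set, whose first return time is $R(a)$ at almost every $[u,\xi]\in Y$ with $u\in V_{b(\xi,a)}$.
\end{itemize}
Let $F_a(\xi)$ be the image of $\xi$ by $b(\xi,a)$. By concatenation we define $R(W)$, $P(W)$, $b(\xi,W)$ and $F_W$ for words $W$, and $b(\cdot,W)$ is tame.

Let $\PP$ be the normalized restriction of $\mu$ to $Y$. The first return map defines a stationary sequence $(\xi_i,a_i)_{i\in\Z}$, with $\xi_i=(z_i,g_i)$ and $\xi_{i+1}=F_{a_i}(\xi_i)$. Given $\xi_0$, the coordinate $u$ is uniform on $V$. Hence the $a_i$ are iid with law $P$, and $(a_i)_{i\ge0}$ is independent of $\xi_0$. The law of $z_0$ has a bounded density.

Two operations turn a labelling into a labelling.
\begin{itemize}
\item \emph{Inducing} on a letter $a^*$. The new letters are the words which end with their only occurrence of $a^*$, and $Y$ is replaced by $\{a_{-1}=a^*\}$.
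\item \emph{Relabelling}. We replace $b(\xi,a)$ by $b(\xi,\sigma_\xi a)$, where the $\sigma_\xi$ are permutations of the alphabet preserving durations, and $\xi\mapsto\sigma_\xi a$ is tame for each $a$. This changes neither $Y$ nor the states $\xi_i$.
\end{itemize}
When the branches do not depend on $g$, we say that $a$ is \emph{$\eps$-regular} at $z$ if $B(z,\eps)\subset D$ and $b(\cdot,a)$ is constant on this ball. A word is $\eps$-regular at $z$ if each of its letters is $\eps$-regular at the point where it is applied. Its branch is then constant on $B(z,\eps)$.

The theorem will be deduced from three lemmas, each of which builds on the one before.

\begin{Lemma}\label{L1}
There are a ball $D'\subset D$, a number $\alpha\in\,]0,1]$ and a labelling with an infinite alphabet and branches independent of $g$, such that $\Omega(D')\subset Y$, every branch ending in $D'$ is the branch of a word, and
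\begin{equation}\label{reg}
\PP(a_0\text{ is not $\eps$-regular at }z_0)\ll\eps^\alpha .
\end{equation}
\end{Lemma}

\begin{Lemma}\label{L2}
By inducing on a letter $a^*$ and relabelling, one obtains a labelling with the following property. For each $\delta>0$ there are a neighbourhood $U$ of $0$ in $E\times G$ and a summable sequence $(\eps_i)$ such that, with probability at least $1-\delta$, the images $\Sigma_i$ of $(\xi_0+U)\cap\Xi$ by the first $i$ letters satisfy
\begin{equation}\label{local}
\Sigma_i\subset B(z_i,\eps_i)\times G\ \text{ for all } i,\qquad \operatorname{diam}\Sigma_i\to0 .
\end{equation}
\end{Lemma}

\begin{Lemma}\label{L3}
There is a labelling for which $\operatorname{diam}F_{a_0\cdots a_i}(\Xi)\to0$ with positive probability.
\end{Lemma}

Let us conclude, using the labelling of Lemma \ref{L3}. The sets $F_{a_{-i}\cdots a_{-1}}(\Xi)$ decrease with $i$ and contain $\xi_0$. Their diameters have the same one-dimensional laws as those in Lemma \ref{L3}, so they tend to $0$ with positive probability. Since $F_{a_0}$ is almost surely continuous at $\xi_0$, this event is shift invariant up to a null set. It therefore has probability one.

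Hence each $\xi_i$ is an a.c.\ function of the sequence of letters. By tameness, so is $b_i=b(\xi_i,a_i)$, and then so is $u=\lim_i\psi_{b_0}\circ\cdots\circ\psi_{b_i}(0)$. Conversely, the letters are a.c.\ functions of the point of $Y$. Thus $T$ is finitarily isomorphic to the tower of height $R(a_0)$ over the iid sequence $(a_i)$. This tower is a Markov chain on the states $(a,l)$, $0\le l<R(a)$. It is mixing because $T$ is, its entropy is $\log\Lambda$, and its return times have exponential tails by (L1). Theorem \ref{field} follows from (R). $\square$

\bigskip
\noindent{\bf Proof of Lemma \ref{L1}.} We first note that, for every $N$, there are arbitrarily small balls $D'\subset D$ in which no branch of depth at most $N$ ends. Indeed, the fixed point $0$ is not in $\overline\Omega$. A typical orbit avoids $\partial\Omega$ and stays at some time for $N$ consecutive steps near $0$. Let $[u,z,g]$ be its next visit to $\Omega$. Then $T^{-n}[u,z',g']\notin\Omega$ for $1\le n\le N$, for all $z'$ near $z$ and all $g'$. By \eqref{branch}, no branch of depth at most $N$ ends at $z'$.

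We now prescribe the number of letters of each duration. Let $c,C$ be as in \eqref{count}. Choose $\theta\in\,]0,\mu(\Omega)/4]$ such that
$$1-\theta\ge e^{-c/2},\qquad(1-\theta)\Lambda>1,\qquad C\theta\sum_{n\ge1}e^{-cn/2}\le\mu(\Omega)/4 .$$
Let $N$ be large, with $\theta\Lambda^N\ge2$. Define $s_1=1$ and $s_{n+1}=s_n-p_n$, where $p_n=0$ for $n\le N$ and $p_n=\Lambda^{-n}\lfloor\theta s_n\Lambda^n\rfloor$ for $n>N$. Then
$$\theta s_n/2\le p_n\le\theta s_n\quad(n>N),\qquad s_k\le e^{c(n-k)/2}s_n\quad(k\le n).$$
The alphabet has $p_n\Lambda^n$ letters of duration $n$, and (L1) holds.

Fix $z\in D$. We select branches from $z$ by induction on the depth. A branch is \emph{free} if it does not extend a selected branch of smaller depth. At depth $n>N$ we select all free branches ending in $D'$, and then the first remaining free branches in a fixed ordering of $\Gamma$, until $p_n\Lambda^n$ branches have been selected. We assign them to the letters of duration $n$, again in this order.

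Let us check that this is possible. For $D''\in\{D,D'\}$, put $\mu''=\mu(\Omega(D''))$ and $e_n=\sup_z|q_n(z,D'')-\mu''|$. The number of free branches of depth $n$ ending in $D''$, divided by $\Lambda^n$, equals
$$q_n(z,D'')-\sum_{k<n}\Lambda^{-k}\sum_{b\text{ selected, of depth }k}q_{n-k}(\lambda^kz+\tau_b,D'').$$
For $n>N$, this differs from $\mu''s_n$ by at most
$$e_n+\sum_{k<n}p_ke_{n-k}\le s_n\Big(Ce^{-cN/2}+\theta\sum_{l\ge1}e_le^{cl/2}\Big).$$
For $D''=D$ and $N$ large, the normalized count is thus at least $\mu(\Omega)s_n/2\ge p_n$. For $D''=D'$, chosen as in the first paragraph, we have $e_l=\mu''$ for $l\le N$ and $e_l\le Ce^{-cl}$ for $l>N$. Taking $N$ large and then $D'$ small, the normalized count is at most $\theta s_n/2\le p_n$. The selection is therefore possible.

A branch ending in $D'$ is either selected, or is the concatenation of a selected branch with a shorter branch ending in $D'$. By induction, it is the branch of a word.

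The branch of a letter of duration $n$ is determined by the conditions $\lambda^kz+\tau_b\in D$ and $\lambda^kz+\tau_b\in D'$, where $b$ has depth $k\le n$, $|\tau_b|<2r_0$ and $V_b\subset V$. There are at most $\Lambda^k$ such $b$ of depth $k$. Each condition is constant on $B(z,\eps)$ outside a set of $z$ of measure $O(\Lambda^k\eps)$. This proves (L2), and shows that the letter is $\eps$-regular outside a set of measure $O(\Lambda^{2n}\eps)$. Once (L3) is known, \eqref{reg} follows from the bound $\sum_np_n\min(1,\Lambda^{2n}\eps)\ll\eps^\alpha$.

Finally, let $\Phi:\Omega\to\Omega$ be equal to $T^{R(a)}$ where $u\in V_{b(z,a)}$, and put $Y=\bigcup_{i\ge0}\Phi^i(\Omega(D'))$. By \eqref{branch}, this set has the product form required in (L3). Since branches ending in $D'$ are branches of words, the $\Phi$-orbit of a point passes through all its later visits to $\Omega(D')$. Hence $\Phi$ is the first return map to $Y$. Moreover, a typical $x$ belongs to $Y$ if and only if it is on the $\Phi$-orbit of its last visit to $\Omega(D')$ at a time $\le0$. This involves finitely many conditions, each of which is locally constant at almost every point. Thus the indicator of $Y$ is a.c. $\square$

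\bigskip
\noindent{\bf Proof of Lemma \ref{L2}.} Let $L=2^J$ and $I=\{0,\dots,L-1\}^d\subset E^c$, where $J$ depends only on $d$ and is fixed in Step 3. Put $\eta=\min(1/J,\alpha/100)$. We induce on a letter $a^*$ of large duration $n^*$, fixed in Step 1, and call the new letters \emph{runs}. We write $F_W$ for the maps before relabelling and $\widetilde F_W$ for the maps after relabelling. Regularity always refers to the former. Let $\nu$ be the law of $z_0$ after inducing. By Kac's formula and \eqref{reg},
\begin{equation}\label{reg2}
(\nu\otimes P)\{(z,W):\text{the run $W$ is not $\eps$-regular at }z\}\ll\eps^\alpha ,
\end{equation}
where only the implied constant depends on $a^*$.

\medskip
\noindent{\it Step 1: runs with prescribed endpoints.} A \emph{cube} of generation $i$ in $E$ is a product of dyadic intervals of length $2^{-i}$ in the real coordinates and of closed balls of radius $2^{-i}$ at the finite places. In each cube $\Delta$ meeting $D$, fix $z_\Delta\in\Delta\cap D$. A cube of generation $\lfloor k/10\rfloor$ is \emph{$k$-good} if the runs which are not $2^{-k/20}$-regular at $z_\Delta$ have total probability at most $2^{-\alpha k/40}$. For $k$ large, such a run is not $2^{1-k/20}$-regular at any point of $\Delta$. By \eqref{reg2} and Markov's inequality,
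\begin{equation}\label{good}
\nu\{z: z\text{ is not in a $k$-good cube}\}\ll2^{-\alpha k/40}.
\end{equation}
We let $T$ act on $E\times G$ by $(z,g)\mapsto(\lambda z,Tg)$.

\medskip
\noindent{\it Claim. If $n^*$ is large enough, there are integers $k_0<k_1<\cdots$ with the following property. Let $k\ge k_j$, let $n\in\{n_0k,n_0k+1\}$, and let $\Delta$ be $k$-good. Let $(\delta_i)$ be a family of at most $|I|+1$ elements of $E^c\times G$, with $\delta_0=0$, whose $E^c$-components have norm at most $2^{-k/2}$. Then there are at least $2^{-\eta k/10}\Lambda^{n+n^*}$ disjoint families $(W_i)$ of distinct runs of duration $n+n^*$, whose branches are constant on $\Delta$, and such that on $\Delta\times G$}
\begin{equation}\label{steer}
F_{W_i}-F_{W_0}\in T^{n+n^*}\delta_i+B_E(2^{-k})\times G_j .
\end{equation}

Write $\delta_i=(\delta_i',\delta''_i)$. We take $w_0=0$. Applying \eqref{dense} near fixed distinct nonzero points of $B^u(r_0/2)$, we find for $i\ne0$ points $w_i\in B^u(r_0/2)$ and $\gamma_i\in\Gamma$ with
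\begin{equation}\label{wi}
\lambda^nw_i\in\gamma_i+\lambda^n\delta'_i+B(2^{-k}),\qquad\be(\gamma_i)\in T^n\delta''_i+G_j .
\end{equation}
With $\gamma_0=0$, the $\gamma_i$ are distinct for $k$ large.

We look for points $u$ such that none of the orbits of $[u+w_i,z_\Delta,0]$ uses the letter $a^*$ before time $n$. The argument is the induction of the local lemma \cite{EL}. Fix $t_0$ and a box $Q_0\in\mathcal Q_{t_0}$ contained in $B^u(r_0/2)$. Let $\Omega^*$ be the set of $[u,z,g]\in\Omega$ with $u\in V_{b(z,a^*)}$. Let $H_t$ be the union of the boxes of $\mathcal Q_{t+n^*}$ containing a point $u$ such that $T^t[u+w_i,z_\Delta,0]\in\Omega^*$ for some $i$.

For each $i$, a box of $\mathcal Q_t$ translated by $w_i$ meets a bounded number of the disjoint sets $V_b$ of depth $t$ with $\lambda^tz_\Delta+\tau_b\in D$. Each of them contributes one translate of $\lambda^{-t-n^*}V$. Hence $H_t$ fills a proportion at most $\vartheta=C\Lambda^{-n^*}$ of every box of $\mathcal Q_{\max(t,t_0)}$, where $C$ does not depend on $a^*$, $k$ or $t$.

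Let $A_t=Q_0\setminus\bigcup_{0\le s<t}H_s$. Since $A_{t-n^*}$ is a union of boxes of $\mathcal Q_{\max(t,t_0)}$, we have $m(A_t)-m(A_{t+1})\le\vartheta\,m(A_{t-n^*})$. If $\vartheta n^*\le1/4$, it follows by induction on $t$ that $m(A_{t-n^*})\le2m(A_t)$ and
$$m(A_{t+1})\ge(1-2\vartheta)\,m(A_t).$$

Let $D''$ be the ball concentric with $D'$ and of half its radius. By Lemma \ref{equi} there are $n_3$ and $c_0>0$, independent of $a^*$, such that in each box of $\mathcal Q_{n-n_3}$ a proportion at least $c_0$ of the points $u$ satisfy
\begin{equation}\label{land}
T^n[u,z_\Delta,0]\in\{[u',z',g']:u'\in B^u(r_0/2),\ z'\in D'',\ g'\in G\}.
\end{equation}
The set $A_{n-n_3-n^*}$ is a union of such boxes. For $n^*$ large, the points of $A_n$ satisfying \eqref{land} therefore have measure at least
$$\big(c_0-2\vartheta(n_3+n^*)\big)\,m(A_{n-n_3-n^*})\ge\tfrac12c_0(1-2\vartheta)^nm(Q_0).$$

Such a point $u$ lies in $V_b$ for a branch $b=(n,\gamma)$ from $z_\Delta$. By \eqref{wi} and \eqref{land}, for $k$ large, $b_i=(n,\gamma+\gamma_i)$ is a branch ending in $D'$ and $u+w_i\in V_{b_i}$. It is the branch of a word $W'_i$, and this word does not contain $a^*$ since $u\in A_n$. Thus $W_i=W_i'a^*$ is a run.

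We obtain in this way at least $c(1-2\vartheta)^n\Lambda^n$ families, one for each $\gamma$, and each meets at most $(|I|+1)^2$ of them. We fix $n^*$ so large that $(1-2\vartheta)^{n_0}>2^{-\eta/10}$. For $k$ large we can then extract $2^{1-\eta k/10}\Lambda^{n+n^*}$ disjoint families. We discard those containing a run which is not $2^{-k/20}$-regular at $z_\Delta$. Since $\Delta$ is good, there are at most $2^{-\alpha k/40}\Lambda^{n+n^*}$ of them, so at least half remain.

In a remaining family the branches are constant on $\Delta$. The endpoints of the $b_i$ are within $2^{1-k/2}$ of that of $b_0$, so the last letter $a^*$ uses the same branch for all $i$. Then \eqref{steer} follows from \eqref{branch} and \eqref{wi}. The claim is proved.

\medskip
\noindent{\it Step 2: the relabelling.} We use two kinds of permutations. They act on runs of different durations, since $n_0\ge2$.

\emph{First kind, level $k\ge k_0$.} Let $\rho=2^{-k}$, and let $j$ be the largest index with $k_j\le k$. In each $k$-good cube $\Delta$, apply the claim with $n=n_0k$ and $\delta_i=(-\rho i,0)$, $i\in I$. Keep a number of families which is a multiple of $2^k$, in such a way that their runs have total probability $f_k\in[\rho^\eta/2,\rho^\eta]$. This is possible for $k_0$ large, because $\Lambda^{n_0}\ge8$. Distribute these families equally among the \emph{phases} $\phi=l\rho^2(1,\dots,1)\in E^c$, $0\le l<2^k$. For $z\in\Delta$, with component $z^c$ in $E^c$, and for a family of phase $\phi$, set
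$$\sigma_\xi W_i=W_{\iota},\qquad\iota=\lfloor(z^c-\phi)/\rho\rfloor-i\pmod L ,$$
all operations being taken coordinate by coordinate. By \eqref{steer}, for every run $W$ of duration $n_0k+n^*$, we have on $\Xi$
\begin{equation}\label{near1}
\widetilde F_W-F_W\in B_E(4L\rho)\times G_j .
\end{equation}

\emph{Second kind, level $j\ge1$.} Choose integers $\ell_j\ge20k_j$ growing fast enough, and put $k=\ell_j$. Consider a $k$-good cube $\Delta$ and an ordered pair of distinct classes $g+G_j$, $g'+G_j$ with $g'-g\in G_{j-1}$. Apply the claim with $n=n_0k+1$ and $\delta_1=(0,g'-g)$, and keep $\lceil2^{-\eta k/5}\Lambda^{n+n^*}\rceil$ pairs $(W_0,W_1)$. If $\ell_j$ is large compared with $|G/G_j|$, this can be done greedily so that all the runs kept for $\Delta$ are distinct. Let $\sigma_\xi$ exchange $W_0$ and $W_1$ when $\xi\in\Delta\times(g+G_j)$.

By \eqref{steer}, on $\Delta\times G$ the map $\widetilde F_{W_0}$ sends the classes of $g$ and $g'$ to the same class modulo $G_j$. Moreover, for every run $W$ of this duration,
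\begin{equation}\label{near2}
\widetilde F_W-F_W\in B_E(2^{-\ell_j})\times G_{j-1}.
\end{equation}
All other runs are fixed by $\sigma_\xi$. The functions $\xi\mapsto\sigma_\xi W$ are tame.

\medskip
\noindent{\it Step 3: contraction in $E$.} Call $z$ \emph{$\eps$-safe} if, for every integer $l$ with $2^{-l}\le2\eps$, the point $z$ lies in an $l$-good cube and $B(z,2^{-l})$ lies in a single cube of generation $\lceil3l/4\rceil$. By \eqref{good},
\begin{equation}\label{safe}
\nu\{z\text{ is not $\eps$-safe}\}\ll\eps^{\alpha/40}.
\end{equation}
Let $z$ be $\eps$-safe, let $0<r\le\eps$, and define $l$ by $2^{-l-1}<r\le2^{-l}$. We define a radius $r'=r'(z,r,W)$. If the duration of $W$ is not of the first kind, we put $r'=r$. Otherwise let $k$ be its level and $\rho=2^{-k}$.

If $k>3l/2$, we put $r'=r+8L\rho$. If $k\le3l/2$, then $B(z,r)$ lies in one cube of generation $\lfloor k/10\rfloor$, and we put $r'=r$ unless $W$ is a member $W_i$ of a family kept for this cube. In that case, let $\phi$ be the phase of the family. The \emph{small cells} are the sets $\phi+\rho(h+[0,1[^d)$, and the \emph{large cells} are the sets $\phi+\rho(i+Lh+[0,L[^d)$, for $h\in\Z^d$. We let $r'$ be the least of the applicable values among
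$$\begin{array}{ll}
r&\text{if the projection of $B(z,r)$ on $E^c$ lies in one small cell,}\\
5\rho&\text{if it lies in one large cell,}\\
r+8L\rho&\text{in any case.}
\end{array}$$

If $W$ is $\eps$-regular at $z$ and its duration is not of the second kind, then the $E$-component of $\widetilde F_W$ on $B(z,r)\times G$ stays at distance less than $r'$ from its value at $z$. For the value $r$, a single branch is used. For the value $r+8L\rho$, this is \eqref{near1}. For the value $5\rho$, note that $z^c\mapsto z^c-\rho\iota$ maps a large cell into one small cell. It then suffices to use \eqref{steer} and the contraction of $E^s$ by $\kappa^{n_0k}\le\rho$.

We show that, for a suitable $J$ and for $\eps$ small,
\begin{equation}\label{drift}
\sum_WP(W)\,r'(z,r,W)^{1/2}\le r^{1/2}(1-r^\eta).
\end{equation}
The levels $k>3l/2$ contribute $O(Lr^{1/2})$ to the mean of $(r'/r)^{1/2}-1$. The levels $k\le3l/8$ contribute at most $0$. Indeed, $B(z,r)$ then lies in one cube of generation $2k$, hence over one small cell for every phase.

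For the other levels put $x=r/\rho$, and let $e_k$ be the mean of $(r'/r)^{1/2}-1$ given that $W$ belongs to a family of level $k$. Under this conditioning, the index $i$ and the phase are uniform and independent. The ball thus fails to lie over one small cell with probability at most $d(2x+\rho)$. It fails to lie over one large cell with probability at most $d(2x+\rho)/L$. Hence
$$e_k\le\begin{cases}6d(2x+\rho)x^{-1/2}&\text{if }x\le1,\\[2pt]
(5/x)^{1/2}+9d(x/L)^{1/2}-1&\text{if }1<x\le L,\\[2pt]
4L/x&\text{if }x>L.\end{cases}$$
We always have $f_k\le r^\eta x^{-\eta}$. There are $J$ levels with $1<x\le L$. For these the cube is good, by safety, and $f_k\ge r^\eta/4$ because $L^\eta\le2$. Summing the geometric series, the mean of $(r'/r)^{1/2}-1$ is at most
$$(C_d-J/4)\,r^\eta+O\Big(\sum_{k>3l/8}2^{-3k/2}r^{-1/2}\Big)+O(Lr^{1/2}),$$
where $C_d$ depends only on $d$. The second term is $O(r^{1/16})$ and $\eta\le1/100$. Taking $J\ge4C_d+8$, we obtain \eqref{drift}.

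\medskip
\noindent{\it Step 4: iteration.} Put $\eps_t=t^{-1/(2\eta)}$ and $t_j=\lceil2^{\eta\ell_j/2}\rceil$. We may assume that
\begin{equation}\label{tj}
t_j\ge2t_{j-1},\qquad|G/G_j|\,2^{\eta\ell_j/5}\le2^{-j}t_j,\qquad2^{-\ell_j}\le\eps_{2t_j}.
\end{equation}
Let $j_0$ be large. We index the stationary sequence $(\xi_t,W_t)$ of the new labelling from time $s=2t_{j_0}$ on. Let $r_s=s^{-1/\eta}$ and $U=B_E(r_s)\times G_{j_0}$. Let $\Sigma_s=(\xi_s+U)\cap\Xi$ and $\Sigma_{t+1}=\widetilde F_{W_t}(\Sigma_t)$. Let $\zeta$ be the first time $t\ge s$ at which one of the following occurs:
\begin{itemize}
\item[(a)] $r_t>\eps_t$;
\item[(b)] $z_t$ is not $\eps_t$-safe, or $W_t$ is not $\eps_t$-regular at $z_t$;
\item[(c)] $t=2t_j$ for some $j$, and $\Sigma_t$ meets two classes modulo $G_j$.
\end{itemize}
Here the radii are defined for $t<\zeta$ by $r_{t+1}=r'(z_t,r_t,W_t)+2(t/4)^{-2/\eta}$. We prove by induction on $t$ that, for $s\le t<\zeta$:
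\begin{itemize}
\item[(i)] $\Sigma_{t+1}\subset B(z_{t+1},r_{t+1})\times G$;
\item[(ii)] if $t\ge t_j$, then on $\Sigma_t$ the class of $\widetilde F_{W_t}(\xi)$ modulo $G_j$ depends only on the class of $\xi$ modulo $G_j$.
\end{itemize}
Note that (ii) and the failure of (c) imply that $\Sigma_t$ lies in one class modulo $G_j$ when $2t_j\le t<\zeta$.

If $t\ge t_j$, then $r_t\le2^{-\ell_j/4}$, so the integer $l$ of Step 3 is at least $\ell_j/4-1$. Hence $B(z_t,r_t)$ lies in one cube of generation $\lfloor\ell_j/10\rfloor$, and $3l/8\ge k_j$.

Let us check (ii). The map $F_{W_t}$ uses a single branch on $\Sigma_t$, by regularity. A permutation of the first kind and of level $k\le3l/8$ also leads to a single branch. One of level $k>3l/8$ has no effect modulo $G_j$, by \eqref{near1}. A permutation of the second kind and of level $j'>j$ has no effect modulo $G_j$, by \eqref{near2}. One of level $j'\le j$ depends on $\xi\in\Sigma_t$ only through its class modulo $G_{j'}$. This proves (ii).

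For (i), Step 3 leaves only the durations of the second kind, say of level $j$. If $t\ge2t_j$, then $\Sigma_t$ lies in one cube and in one class modulo $G_j$, so a single branch is used. If $t<2t_j$, then \eqref{near2} shows that the radius grows by at most $2^{1-\ell_j}\le2(t/4)^{-2/\eta}$. This proves (i).

It remains to bound $\PP(\zeta<\infty)$. Let $y_t=\E(r_t^{1/2}{\bf1}_{\zeta\ge t})$ and $\bar y_t=\E(r_t^{1/2}{\bf1}_{\zeta\ge t,\,r_t\le\eps_t})\le y_t$. The run $W_t$ is independent of $\xi_s,W_s,\dots,W_{t-1}$. By \eqref{drift} and Jensen's inequality,
$$y_{t+1}\le\bar y_t-\bar y_t^{\,1+2\eta}+Ct^{-1/\eta}.$$
The function $y\mapsto y-y^{1+2\eta}$ is increasing near $0$, and $(t+1)^{-1/(2\eta)}\ge t^{-1/(2\eta)}(1-\frac1{2\eta t})$. For $s$ large, an induction thus gives $y_t\le(\eta t)^{-1/(2\eta)}$. By Markov's inequality, the process stops at time $t$ because of (a) with probability $O(t^{-1/(4\eta)})$.

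The pair $(z_t,W_t)$ has law $\nu\otimes P$. By \eqref{reg2} and \eqref{safe}, the event (b) has probability $O(t^{-\alpha/(80\eta)})$. Both exponents are smaller than $-1$.

For (c), let $j>j_0$. For $t_j\le t\le2t_j$, let $N_t$ be the number of classes modulo $G_j$ met by $\Sigma_t$ if $\zeta\ge t$, and let $N_t=0$ otherwise. By (ii), $N_t$ is nonincreasing. Suppose that $N_t\ge2$ and that $t<2t_j$. Unless the process stops at time $t$, two of these classes are congruent modulo $G_{j-1}$, and the cube containing $B(z_t,r_t)$ is $\ell_j$-good, by safety and \eqref{tj}. By Step 2, runs of total probability at least $2^{-\eta\ell_j/5}$ merge these two classes. In all cases $N_{t+1}<N_t$ with conditional probability at least $2^{-\eta\ell_j/5}$. Summing over $t$,
$$t_j\,2^{-\eta\ell_j/5}\,\PP(N_{2t_j}\ge2)\le|G/G_j| ,$$
and $\PP(N_{2t_j}\ge2)\le2^{-j}$ by \eqref{tj}.

Consequently $\PP(\zeta<\infty)\to0$ as $j_0\to\infty$. On the event $\{\zeta=\infty\}$, the property \eqref{local} holds after a shift of the index. $\square$

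\bigskip
\noindent{\bf Proof of Lemma \ref{L3}.} We keep the notation $(\xi_i,W_i)$ and $\widetilde F$ for the labelling of Lemma \ref{L2}, and we write $F_{a^*}$ for the map of Lemma \ref{L1}. The state $\xi_0$ is the image by $F_{a^*}$ of a state which lies in $D'\times G$ with positive probability, and at which $F_{a^*}$ is almost surely continuous. Apply Lemma \ref{L2} with $\delta$ smaller than this probability, and cover $\Xi$ by countably many small open sets. We find an open set $U^*\subset\Xi$ with $U^*-U^*\subset U$ such that:
\begin{itemize}
\item the event $\mathcal E_0=\{\xi_0\in U^*\text{ and \eqref{local} holds}\}$ has positive probability;
\item $F_{a^*}$ maps into $U^*$ a set $D''\times(g+G_j)$, where $D''\subset D'$ is a ball.
\end{itemize}

By Lemma \ref{equi}, there is $n$ such that every state $\xi$ has a branch of depth $n$ sending it into $D''\times(g+G_j)$. Take the first such branch and follow it by $a^*$. By Lemma \ref{L1}, the result is a concatenation of branches of runs. It is therefore the branch from $\xi$ of a word $w(\xi)$ in the labelling of Lemma \ref{L2}. The function $w$ is tame, $w(\xi)$ has duration $n+n^*$, and $\widetilde F_{w(\xi)}(\xi)\in U^*$.

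Since $(\eps_i)$ is summable, tameness and the Borel--Cantelli lemma show that, almost surely on $\mathcal E_0$, the function $w$ is constant on $\Sigma_i$ for all but finitely many $i$. By dominated convergence, there is a run $W^\dagger$ of duration greater than $n+n^*$ such that
$$\mathcal E=\mathcal E_0\cap\{w\text{ is constant on $\Sigma_i$ whenever $i\ge1$ and }W_{i-1}=W^\dagger\}$$
has positive probability.

We induce on $W^\dagger$, and denote the new letters by $Z$. Fix one value $w^*$ of $w$. We relabel by letting $\sigma_\xi$ exchange $w^*Z$ and $w(\xi)Z$ for every $Z$. This is a well defined involution, because these prefixes do not contain $W^\dagger$, and two distinct words of equal duration are not prefixes of each other. Let $\widehat F$ denote the resulting maps. Then $\widehat F_{w^*Z}(\Xi)\subset\widetilde F_Z(U^*)$.

Cut $(W_i)_{i\ge0}$ into letters $Z_0,Z_1,\dots$. For $l\ge1$, let $\widehat Z_l=\sigma_\xi Z_l$, where $\xi$ is the state $\xi_i$ at which $Z_l$ starts. Each of these permutations preserves $P$ and is determined by the past, so that $Z_0,\widehat Z_1,\widehat Z_2,\dots$ are iid with law $P$. On $\mathcal E$, we have $\widehat F_{\widehat Z_l}=\widetilde F_{Z_l}$ on the corresponding set $\Sigma_i$. The images of $\Xi$ by the successive letters $w^*Z_0,\widehat Z_1,\widehat Z_2,\dots$ are then contained in sets $\Sigma_i$ with $i\to\infty$. Since $P(w^*Z)=P(w^*)P(Z)$, the event of the lemma has probability at least $P(w^*)\PP(\mathcal E)>0$. $\square$

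\subsection{Proof of Theorem \ref{main}}

Let $\mathfrak R$ be the localization of $\mathcal R$ at the multiplicative set generated by the polynomials $\ind^n-1$, $n\ge1$. We call a nonzero $\mathcal R$-module, and its dual automorphism, \emph{elementary} if it embeds in one of the following:
\begin{itemize}
\item[(A)] a field $\F_p(\ind)$, or a number field $\Q(\lambda)$ on which $\ind$ acts as $\lambda\ne0$, where $\lambda$ is not a root of unity;
\item[(B)] the ring $\mathfrak R$.
\end{itemize}

A module $M$ of type (A) is isomorphic to one of those in Theorem \ref{field}. Indeed, for $\F_p(\ind)$ we have $\mathcal O=\F_p[\ind,\ind^{-1}]$. For $\Q(\lambda)$, the ring $\mathcal O$ is the integral closure of $\Z[\lambda,\lambda^{-1}]$. It is a finite module over this ring, so that $\beta\mathcal O\subset\Z[\lambda,\lambda^{-1}]$ for some $\beta\neq0$. In both cases a multiple of $M$ by an element of $K^*$ contains $\mathcal O$.

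We need two more lemmas. Specification is defined in the appendix.

\begin{Lemma}\label{spec}
Elementary automorphisms have specification.
\end{Lemma}

\begin{Lemma}\label{typeB}
An automorphism of type (B) is finitarily isomorphic to a countable product of automorphisms of type (A).
\end{Lemma}

Let $M$ be the dual of $X$. By ergodicity, $M$ embeds in its localization $M\otimes_{\mathcal R}\mathfrak R$. This is a countable module over a Noetherian ring. It is therefore the union of an increasing sequence of submodules, starting from $0$, whose successive quotients have the form $\mathfrak R/\mathfrak p$ with $\mathfrak p$ prime.

A maximal ideal of $\mathcal R$ has a finite residue field, and so contains some $\ind^n-1$. Hence $\mathfrak p$ is $0$, or is generated by a prime number or by an irreducible polynomial with no root of unity among its roots. Intersecting with $M$ and removing repetitions, we get a finite or infinite sequence $0=N_0\subset N_1\subset\cdots$, with union $M$, whose successive quotients are elementary.

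The kernel $H_i$ of $\widehat{N_i}\to\widehat{N_{i-1}}$ is dual to $N_i/N_{i-1}$. By Lemma \ref{spec} and Proposition \ref{lift}, there is a finitary isomorphism from $\widehat{N_i}$ to $\widehat{N_{i-1}}\times H_i$ whose first component is the projection. Since $X$ is the projective limit of the groups $\widehat{N_i}$, it is finitarily isomorphic to $\prod_iH_i$.

By Lemma \ref{typeB} and Theorem \ref{field}, $T$ is thus finitarily isomorphic to a countable product of nontrivial finite-state Bernoulli shifts. By Proposition \ref{prod}, it is finitarily isomorphic to a Bernoulli shift with a countable alphabet. The other assertions follow from (R) and (P), entropy being an isomorphism invariant. $\square$

\bigskip
\noindent{\bf Proof of Lemma \ref{spec}.} For type (B), given $\eps$, there are $\beta_1,\dots,\beta_l\in M$ such that $\|x\|\le\eps$ as soon as all the $x(\beta_i)$ are close enough to $0$ in $\R/\Z$. Write $\beta_i=f_i/f$, with $f_i\in\mathcal R$ and $f$ a product of polynomials $\ind^n-1$. Every character of $M$ extends to $\mathfrak R$, and the values $x(\ind^n/f)$, $n\in\Z$, of a character of $\mathfrak R$ can be prescribed freely. The value $x(\ind^n\beta_i)$ involves only those $x(\ind^{n'}/f)$ with $|n'-n|$ bounded. Specification follows by pasting these sequences.

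For type (A) we use the coordinates of Section 3.1. Given $\eps$ and $j$, Lemma \ref{equi} provides a gap $\ell$ such that, for $n\ge\ell$ and $x\in X$, there is $u\in B^u(2\eps)$ with $x+\be(\lambda^nu)\in\be(B_E(\eps))+G_j$. Here the unstable part of the error has been absorbed in $u$. The last set is forward invariant.

We treat the intervals from left to right. When passing from an interval ending at time $n'$ to the next one, we add to the current point a correction $\be(\lambda^{-n'}u)$, with $u$ as above. From the start of the new interval on, the error then lies in $\be(B_E(\eps))+G_j$. At any given time, all later corrections add up to an element of $\be(B^u(2\eps/(1-\kappa)))$. This proves specification. $\square$

\bigskip
\noindent{\bf Proof of Lemma \ref{typeB}.} Let $M\subset\mathfrak R$ and $X=\widehat M$. For a prime number $p$, let $H^{(p)}$ be the annihilator of $M\cap p\mathfrak R$. Its dual embeds in $\mathfrak R/p\mathfrak R\subset\F_p(\ind)$, and is nonzero for $p$ large. So $H^{(p)}$ is then of type (A), while $X/H^{(p)}$ is again of type (B).

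Given $\eps$, the subgroup $H^{(p)}$ satisfies \eqref{shadow} below for $p$ large. To see this, take $f$ as in the previous proof, extend $x$ to $\mathfrak R$, and round each $x(\ind^n/f)$ to a nearest multiple of $1/p$. This defines a character of $f^{-1}\mathcal R/pf^{-1}\mathcal R$, a group which embeds in $\mathfrak R/p\mathfrak R$. Extend it to $\mathfrak R/p\mathfrak R$, and let $h\in H^{(p)}$ be the resulting character of $M$. Then $(x-h)(\ind^n\beta_i)=O(1/p)$, uniformly in $n$ and $x$.

By Proposition \ref{lift}, there is a finitary isomorphism $\Psi_1:Z\times X_1\to X$, with $Z$ of type (A) and $X_1$ of type (B). Suppose that we have built a finitary isomorphism
$$\Psi_i:Z\times H_1\times\dots\times H_{i-1}\times X_i\to X ,$$
with $X_i$ of type (B), continuous on a set $Y_i$ of full measure. We use the maximum distance on the product. Choose $\eps_i$ so small that, with probability at least $1-2^{-i}$, a point $y\in Y_i$ satisfies
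\begin{equation}\label{osc}
\|\Psi_i(y')-\Psi_i(y)\|<1/i\quad\text{for all $y'\in Y_i$ within distance $9\eps_i$ of $y$.}
\end{equation}
Choose a closed neighbourhood $U_i$ of $0$ in $Z$ of measure at most $2^{-i}$. Choose a subgroup $H_i\subset X_i$ of type (A) satisfying \eqref{shadow} with $\eps_i$, and such that $X_{i+1}=X_i/H_i$ is of type (B). Proposition \ref{lift} gives an equivariant a.c.\ lift $s_i:Z\times X_{i+1}\to X_i$ with $\|s_i(\omega,x)\|\le4\eps_i$ for $\omega\notin U_i$. We set
$$\Psi_{i+1}(\omega,h_1,\dots,h_i,x)=\Psi_i(\omega,h_1,\dots,h_{i-1},h_i+s_i(\omega,x)).$$

The coordinates $\omega,h_1,h_2,\dots$ define an a.c., equivariant and measure preserving map $\Phi:X\to Z\times\prod_iH_i$. By the Borel--Cantelli lemma, for almost every $x$ and all large $i$, we have $\omega\notin U_i$ and $\Psi_i^{-1}(x)$ satisfies \eqref{osc}. If $x'$ is typical and $\Phi(x')$ is close enough to $\Phi(x)$, then $\omega'\notin U_i$ and $\Psi_i^{-1}(x')$ is within $9\eps_i$ of $\Psi_i^{-1}(x)$. Hence $\|x'-x\|<1/i$. Thus $\Phi$ is injective on a set of full measure, and its inverse is continuous on the image of this set. $\square$

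\section{Appendix}

This section contains the two general results used in Section 3.2. The first is a finitary version, with control of the size of the solution, of Lind's splitting theorem \cite{L78,L81}.

An automorphism $T$ of a compact abelian group $H$ has \emph{specification} if for every $\eps>0$ there is a gap $\ell$ with the following property. Given finitely many intervals $I_i\subset\Z$ at mutual distances at least $\ell$, and points $h_i\in H$, there is $h\in H$ such that $\|T^n(h-h_i)\|\le\eps$ for all $i$ and all $n\in I_i$.

\begin{Proposition}\label{lift}
Let $H$ be a closed subgroup of $X$ with $TH=H$, on which $T$ has specification. Let $Z$ be a nontrivial compact metrizable abelian group with an ergodic automorphism. Assume that either $Y=Z=X/H$, or $Y=Z\times X/H$, and let $\omega:Y\to Z$ and $\pi:Y\to X/H$ be the projections.
\begin{itemize}
\item[1.] There is an equivariant a.c.\ map $s:Y\to X$ which lifts $\pi$. In particular, if $X/H$ is nontrivial, $(y,h)\mapsto s(y)+h$ is a finitary isomorphism from $X/H\times H$ to $X$.
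\item[2.] Let $U$ be a neighbourhood of $0$ in $Z$, and assume that
\begin{equation}\label{shadow}
\text{for every $x\in X$ there is $h\in H$ with }\ \sup_{n\in\Z}\|T^n(x-h)\|\le\eps .
\end{equation}
Then $s$ can be chosen so that $\|s(y)\|\le4\eps$ whenever $\omega(y)\notin U$.
\end{itemize}
\end{Proposition}

\noindent{\bf Proof.} We write $T$ for all the automorphisms. We use the following selection rule. If $(\varphi_h)$ is a countable family of real a.c.\ functions with $\inf_h\varphi_h\le\delta$, there is an a.c.\ choice $y\mapsto h(y)$ such that $\varphi_{h(y)}(y)<2\delta$. Indeed, take $\delta'\in\,]\delta,2\delta[$ which is not an atom of the law of any $\varphi_h$, and choose the first $h$ with $\varphi_h(y)<\delta'$.

Give $X/H$ the quotient distance. Applying the rule repeatedly to a countable dense subset of $X$, we get a.c.\ maps $x_i:Y\to X$ such that $x_i+H$ is within $2^{-i}$ of $\pi$ and $\|x_{i+1}-x_i\|\le2^{1-i}$. Their uniform limit $s_0$ is an a.c.\ lift of $\pi$, not equivariant in general.

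For Item 1, take $\eps=1$ and $U=Z$. For $i\ge1$, let $\ell_i$ be the gap associated with $2^{-i}\eps$. Let $U\supset U_1\supset U_2\supset\cdots$ be neighbourhoods of $0$ in $Z$ with diameters tending to $0$. Choose decreasing balls $A_i$ centred at $0$, with null boundaries, such that $T^nA_i\subset U_i$ for $|n|\le\ell_i$. By ergodicity of $Z$, the visits of $\omega$ to $A_i$ cut almost every orbit of $Y$ into finite \emph{$i$-blocks}, each ending with such a visit. Every $(i+1)$-block is a union of $i$-blocks, and the block containing a point is an a.c.\ function of this point.

We construct a.c.\ lifts $s_i$ which follow a true orbit of $T$ along each $i$-block. On the $1$-block starting at $y$, put $s_1(T^ny)=T^n(s_0(y)-h)$. For Item 1 we take $h=0$. For Item 2, we select $h$ in a countable dense subset of $H$ so that $\|s_1\|<2\eps$ on the block.

Suppose that $s_i$ is constructed, and consider the $(i+1)$-block starting at $y$. On each of its $i$-blocks, the differences $T^ns_i(y)-s_i(T^ny)$ form a piece of an orbit in $H$. Remove the times at distance at most $\ell_i$ from a visit to $A_i$. What remains is a union of intervals, each contained in an $i$-block, at mutual distances at least $\ell_i$. By specification and the selection rule, there is an a.c.\ choice of $h\in H$ whose orbit follows these pieces within $2^{1-i}\eps$. We put $s_{i+1}(T^ny)=T^n(s_i(y)-h)$ on the block. Then
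$$\|s_{i+1}-s_i\|\le2^{1-i}\eps\quad\text{outside }\omega^{-1}(U_i).$$

The sequence $(s_i)$ thus converges locally uniformly on a full measure subset of $\{\omega\ne0\}$, and its limit $s$ is an a.c.\ lift of $\pi$. At almost every $y$ we have $s_i(Ty)=Ts_i(y)$ for $i$ large, so $s$ is equivariant. In Item 2, we have $\|s\|\le2\eps+\sum_{i\ge1}2^{1-i}\eps=4\eps$ outside $\omega^{-1}(U)$.

Finally, when $Y=X/H$, the map $(y,h)\mapsto s(y)+h$ sends the product of the Haar measures to $\mu$. Its inverse $x\mapsto(x+H,\,x-s(x+H))$ is a.c. $\square$

\medskip
An infinite product of Bernoulli shifts is a Bernoulli shift, but one of its symbols cannot be read from finitely many factors. The next result removes this difficulty. Its proof uses the bracket matching of Meshalkin \cite{Me}.

\begin{Proposition}\label{prod}
A countable product of nontrivial finite-state Bernoulli shifts is finitarily isomorphic to a Bernoulli shift with a countable alphabet.
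\end{Proposition}

\noindent{\bf Proof.} We may assume that the product is infinite. Let $L_k=2^{k+k_0}$ for $k\ge1$. Let $(\omega_n)$ be an iid sequence with values in $\{0,1,2,\dots\}$ such that $\PP(\omega_0=k)=1/L_k$ for $k\ge1$. For $k_0$ large, its entropy is smaller than that of the first factor. By (R), this factor is finitarily isomorphic to the product of $(\omega_n)$ with a finite-state Bernoulli shift. It is therefore enough to treat $(\omega_n)\times\prod_{k\ge1}B_k$, where $B_k$ has a finite alphabet $\mathcal A_k$.

Fix $k\ge1$. At each site $n\in\Z$, write $L_k$ opening brackets if $\omega_n=k$, and then in any case one closing bracket. The excess of opening brackets is a centred random walk, which is recurrent. Almost surely, every bracket is thus matched, and its partner is found by reading finitely many $\omega_n$. Move the symbol of $B_k$ at site $n$ to the opening bracket matched with the closing bracket of $n$.

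Once this is done for all $k$, a site with $\omega_n=k\ge1$ carries the symbol $k$ and one word of $\mathcal A_k^{L_k}$, and a site with $\omega_n=0$ carries only the symbol $0$. The moves depend only on $(\omega_n)$, so these new symbols are iid, with values in a countable set. Each new symbol is determined by finitely many of the old coordinates, and each old coordinate by finitely many new symbols. $\square$

\end{document}
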